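# The critical 2d stochastic heat flow: smooth density and exact lower tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the mass that the critical two-dimensional stochastic heat flow, started from flat data, gives to a disc. We prove that $Z$ has a $C^\infty$ density, strictly positive on $(0,\infty)$, and that
$$\log P(Z\le e^{-x})\sim-\frac{3+2\sqrt2}{12}\,\frac{x^3}{\log x},\qquad x\to\infty .$$
For compactly supported initial data the constant is divided by four. The best previous estimate was the one-sided bound $P(Z\le e^{-x})\le e^{-cx^2}$.

## 1. Introduction

The critical 2d stochastic heat flow (SHF) $\mathscr Z^\theta_{0,t}(dy,dz)$ was constructed by Caravenna, Sun and Zygouras [CSZ1]. It is the scaling limit of planar directed polymers, and of the mollified stochastic heat equation [T], in the critical window. We normalise it to have mean $p_t(z-y)\,dy\,dz$, where $p_t(y)=(2\pi t)^{-1}e^{-|y|^2/2t}$.

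Call a function on $\mathbb R^2$ a *bump* if it is Borel, bounded, nonnegative, compactly supported, and bounded away from zero on some disc. Fix $\theta\in\mathbb R$, $t>0$ and a bump $\varphi$, and set
$$Z=\iint\varphi(y)\psi(z)\,\mathscr Z^\theta_{0,t}(dy,dz).$$
We treat two cases, indexed by the number $n$ of localised ends:

- $n=1$: $\psi\equiv1$. By time reversal, this is the flow from flat data tested against $\varphi$.
- $n=2$: $\psi$ is a bump.

### Previous results

The small values of $Z$ are the subject of Open Problem 5 in [CSZ2].

- Clark and Tsai [CT] and Nakashima [N] proved that $Z>0$ almost surely.
- Nakashima proved $P(Z\le e^{-x})\le\exp(-cx^{\delta})$ for every $\delta<2/3$ and large $x$.
- Liu and Xie [LX] used Ehrhard's inequality to prove, for $n=1$, the Gaussian bound $P(Z\le e^{-x})\le\exp(-cx^2)$ for large $x$. They also proved $EZ^{-p}\le e^{Cp(p+1)}$, which settled the finiteness of negative moments. Their method is a main input to the construction of the critical 2d KPZ process [B+].

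To my knowledge, the true order of the lower tail was unknown, and no quantitative lower bound was available. The concavity property in [LX] gives absolute continuity away from the bottom of the support, but it does not give continuity of the density. For comparison, in one space dimension the far lower tail has exponent $5/2$ [CG].

### New results

**Theorem 1.** $Z$ has a density $f$ which, extended by zero to $(-\infty,0]$, belongs to the Schwartz space $\mathcal S(\mathbb R)$. The densities of the approximations $Z_\varepsilon$ defined in Section 2 converge to $f$ in $\mathcal S(\mathbb R)$.

**Theorem 2.** For all $\theta,t,\varphi,\psi$ as above,
$$\lim_{x\to\infty}\frac{\log x}{x^3}\,\log P(Z\le e^{-x})=-I_n,\qquad I_n=\frac{3+2\sqrt2}{12\,n^2}.$$

**Corollary 3.** The density $f$ is strictly positive on $(0,\infty)$, and $\log f(e^{-x})\sim-I_nx^3/\log x$. Moreover,
$$\log EZ^{-p}\sim\frac{2n(2-\sqrt2)}3\,p^{3/2}\sqrt{\log p},\qquad p\to\infty .$$

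### Method and credit

Theorem 1 uses an idea of Kabanov and Pergamenshchikov [KP, Section 5], developed for ruin probabilities following suggestions of Marc Yor. To show that an exponential functional has a smooth density, they isolate one Gaussian coordinate in which it is monotone. They then freeze everything else and move all derivatives onto the Gaussian density.

For the SHF, the effect of any fixed coordinate of the noise vanishes in the limit. We therefore split the noise in two, guided by the conditional chaos structure of [CT], and let the first part choose a monotone direction in the second.

Theorem 2 needs further ideas. For the upper bound we spread the paths over an expanding disc and apply Ehrhard's inequality. This use of Ehrhard's inequality follows [PV, Ch, LX], and spreading paths by Girsanov's theorem appears in [N]. For the lower bound we shift the noise by an adapted control that acts as a killing potential. Both bounds use a parabolic profile, of the kind found in non-rigorous optimal-fluctuation calculations for KPZ [KK, MKV]. Those calculations also suggest the power $3$ in two dimensions.

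## 2. Preliminaries

Let $j$ be a smooth radial probability density supported in the unit disc. Put $j_\varepsilon=\varepsilon^{-2}j(\cdot/\varepsilon)$, $J_\varepsilon=j_\varepsilon*j_\varepsilon$, and
$$\beta^2=\beta_\varepsilon^2=\frac{2\pi}{|\log\varepsilon|}+\frac{\kappa}{|\log\varepsilon|^2}.$$
Let $\xi$ be white noise on $H=L^2([0,t]\times\mathbb R^2)$. For continuous paths $B,B'$, set $k_B(s,y)=j_\varepsilon(y-B_s)$ and
$$W(B)=e^{\beta\xi(k_B)-\beta^2\|k_B\|^2/2},\qquad L(B,B')=\beta^2\int_0^tJ_\varepsilon(B_s-B'_s)\,ds .$$
Then $EW(B)W(B')=e^{L(B,B')}$. We write $W_{s,s'}$ and $L_{s,s'}$ for the same objects on the time interval $[s,s']$.

Let $\mathfrak m$ be Wiener measure with Lebesgue-distributed starting point. It is stationary and reversible. Define
$$\mu(dB)=\varphi(B_0)\psi(B_t)\,\mathfrak m(dB),\qquad Z_\varepsilon=\int W\,d\mu .$$

We use four known results.

**(F1)** [T, Proposition 1.5]. For the value of $\kappa$ corresponding to $\theta$, the $(B_0,B_t)$-marginal of $W\,d\mathfrak m$ converges in law, in the vague topology, to $\mathscr Z^\theta_{0,t}$.

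**(F2)** [GQT, BC]. For every $\kappa$ and all $\varphi,\psi\in L^2$, each positive integer moment of $Z_\varepsilon$ has a finite limit. For bumps, the explicit limit of the second moment is strictly increasing in $\kappa$.

**(F3)** [E]. If $F$ is a convex function of a finite Gaussian vector, then $y\mapsto\Phi^{-1}(P(F\le y))$ is concave. Here $\Phi$ is the standard normal distribution function.

**(F4)** [BD]. If $\Psi$ is bounded and measurable, and $w$ is predictable with $E\|w\|_H^2<\infty$, then
$$Ee^{-\Psi(\xi)}\ge\exp\big(-E\Psi(\xi-w)-\tfrac12E\|w\|_H^2\big).$$

The mean measure in (F1) does not depend on $\varepsilon$. Approximating $\varphi\otimes\psi$ in $L^1$ of that measure gives $Z_\varepsilon\Rightarrow Z$ in both of our cases.

Moments also stay bounded when $\psi\equiv1$. Indeed, let $Q$ be the unit square and $z\in\mathbb Z^2$. Shifting paths by $sz/t$, and using Girsanov's theorem and the shear invariance of $\xi$, gives
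$$\|Z_\varepsilon(\varphi,1_{Q+z})\|_p\le e^{C|z|-|z|^2/2t}\,\|Z_\varepsilon(\varphi,1_Q)\|_p .$$
Summing over $z$, we get in both cases
$$\limsup_{\varepsilon\to0}EZ_\varepsilon^p<\infty\qquad\text{for all }p\ge1. \tag{1}$$

### The two-particle function

For a standard planar Brownian motion $B$ started at $0$, define
$$U_\varepsilon(\tau)=\beta^2\int J_\varepsilon(z)\,E\exp\Big(\beta^2\int_0^\tau J_\varepsilon(z+\sqrt2B_s)\,ds\Big)dz .$$
Expanding the exponential gives
$$U_\varepsilon(\tau)=\sum_{m\ge1}\beta^{2m}\int_{0=t_1<\dots<t_m\le\tau}\int\prod_{i=1}^mJ_\varepsilon(z_i)\prod_{i=2}^mp_{2(t_i-t_{i-1})}(z_i-z_{i-1})\,dz\,dt_2\cdots dt_m. \tag{2}$$
The next lemma is standard (see [BC, GQT]). We include its proof to fix the constant $4\pi$.

**Lemma 4.** There is $\vartheta\in\mathbb R$ such that, for every $\tau\ge0$,
$$U_\varepsilon(\tau)\to U(\tau):=4\pi\int_0^\infty\frac{e^{\vartheta a}\tau^a}{\Gamma(a+1)}\,da .$$
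The same holds if $\kappa$ is replaced by $\kappa+o(1)$. Moreover, $U(\tau)\sim4\pi/\log(1/\tau)$ as $\tau\to0$, and $\tau U'(\tau)$ is bounded on $(0,t]$.

*Proof.* Let $e=\sqrt{J_1}$, a unit vector in $L^2(\mathbb R^2)$. By (2) and scaling, the Laplace–Stieltjes transform of $U_\varepsilon$ at $\gamma$ is $\sum_{m\ge1}\beta^{2m}\langle e,T^{m-1}e\rangle$. Here $T$ is the positive operator with kernel $(2\pi)^{-1}e(z)K_0(\varepsilon\sqrt\gamma\,|z-z'|)e(z')$.

The expansion of the Bessel function $K_0$ at zero gives, in Hilbert–Schmidt norm,
$$T=\frac{2|\log\varepsilon|-\log\gamma}{4\pi}\,e\otimes e+T_0+o(1),$$
with $T_0$ independent of $\varepsilon$ and $\gamma$. Also $\beta^{-2}=|\log\varepsilon|/2\pi-\kappa/4\pi^2+o(1)$.

Put $\vartheta=\kappa/\pi+4\pi\langle e,T_0e\rangle$, and write $\beta^{-2}-T$ in blocks along $\mathbb Re\oplus e^\perp$. The first diagonal entry tends to $(\log\gamma-\vartheta)/4\pi$. The off-diagonal blocks are bounded, and the other diagonal block is at least $\beta^{-2}-C\to\infty$.

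So for $\log\gamma>\vartheta$ and small $\varepsilon$ the series converges. By the Schur complement formula its sum tends to $4\pi/(\log\gamma-\vartheta)$, which is the transform of $U$. The continuity theorem gives the convergence. The last two assertions follow from the formula for $U$. ∎

### Consequences of Ehrhard's inequality

Throughout, $\zeta$ denotes a standard normal variable. Say that $X$ is *of convex type* if $X\overset d=g(\zeta)$ for a convex nondecreasing $g:\mathbb R\to\mathbb R$. This property passes to limits in law, because quantile functions converge.

Call $Y=\int e^{\xi(k)}\,m(dk)$ an *exponential sum* if $m$ is a finite nonzero positive measure on a bounded subset of the Hilbert space of the noise.

If the $Y_i$ are exponential sums and $\alpha_i\ge0$, then any finite sum $\sum_i\alpha_i\log Y_i$ is of convex type. To see this, replace each $Y_i$ by its conditional expectation given finitely many coordinates of $\xi$. The resulting function of these coordinates is convex, so (F3) applies. Then let the number of coordinates tend to infinity.

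**Lemma 5.**

(a) If $Y$ is an exponential sum with $EY\ge c>0$ and $EY^2\le C$, then for each $p>0$ the moment $EY^{-p}$ is bounded in terms of $p,c,C$ only.

(b) Let $X_m$ be of convex type. Suppose that $X_m-X'_m\to0$ in probability and $\limsup E(X_m')^2\le1$. Then, for any $y_m\to\infty$,
$$P(X_m\le-y_m)\le\exp\big(-(1-o(1))\,y_m^2/2\big).$$

*Proof.* (a) Write $\log Y\overset d=g(\zeta)$. By the Paley–Zygmund inequality, $g(z_0)\ge\log(c/2)$ for some $z_0=z_0(c,C)$. Markov's inequality bounds $g(z_0+1)$ from above. Convexity then gives $g(z)\ge\log(c/2)-C'(z_0-z)_+$, which proves (a).

(b) Write $X_m\overset d=g_m(\zeta)$. By tightness, every subsequence has a further subsequence along which $g_m\to g$ pointwise, with $g$ convex and nondecreasing. Fatou's lemma gives $Eg(\zeta)^2\le1$.

Fix $\eta>0$. If all slopes of $g$ were at least $1+\eta$, we would have $\operatorname{Var}g(\zeta)\ge(1+\eta)^2$. Hence $g(-K)-g(-K-1)<1+\eta$ for some $K$, and the same holds for $g_m$ with $m$ large.

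By convexity, $g_m(-z)\ge-C-(1+\eta)z$ for all $z\ge0$. Along the subsequence, therefore, $P(X_m\le-y_m)\le\Phi(-(y_m-C)/(1+\eta))$ for large $m$. Since $\eta$ and the original subsequence were arbitrary, (b) follows. ∎

## 3. Proof of Theorem 1

All moment bounds in this section are uniform in small $\varepsilon$.

**Step 1: a monotone direction.** Put $\beta_2=1/|\log\varepsilon|$ and $\beta_1^2=\beta^2-\beta_2^2$, so that $\beta_1$ corresponds to the parameter $\kappa-1$. Write $\beta\xi=\beta_1\xi_1+\beta_2\xi_2$ with independent white noises, and factor $W=W_1W_2$ accordingly, with $EW_1=EW_2=1$. Define
$$v=\beta_2\int k_B\,W_1(B)\,\mu(dB)\in H,\qquad e=\frac v{\|v\|},\qquad c_B=\beta_2\langle k_B,e\rangle\ge0 .$$
These depend only on $\xi_1$, and
$$\int c_BW_1(B)\,\mu(dB)=\|v\|>0. \tag{3}$$

The variable $\zeta=\xi_2(e)$ is standard normal and independent of $(\xi_1,\xi_2-\zeta e)$. Hence
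$$Z_\varepsilon=S(\zeta),\qquad S(z)=\int e^{c_Bz}\,M(dB),$$
where $M(dB)=e^{-c_B\zeta}W(B)\mu(dB)$, and the random function $S$ is independent of $\zeta$. By (3), $S'>0$.

**Step 2: all derivatives have bounded moments.** Since $c^m\le m!\,e^c$ for $c\ge0$, we have $0\le S^{(m)}(z)\le m!\,S(z+1)$. Moreover,
$$ES(\zeta+1)^p=E\big[S(\zeta)^pe^{\zeta-1/2}\big]\le e^{1/2}(EZ_\varepsilon^{2p})^{1/2}.$$
By (1), every $S^{(m)}(\zeta)$ is bounded in every $L^p$. So is $\|v\|$, because (3) says that $\|v\|=E[S'(\zeta)\mid\xi_1]$.

**Step 3: the first derivative has bounded negative moments.** Consider
$$Y=\|v\|\,S'(\zeta)=\beta_2^2\iint\langle k_B,k_{B'}\rangle\,W(B)W_1(B')\,\mu(dB)\mu(dB').$$
This is an exponential sum in $(\xi_1,\xi_2)$, and $EY^2$ is bounded by Step 2. Write $q=\langle k_B,k_{B'}\rangle$. Since $y\ge1-e^{-y}$,
$$EY=\iint\beta_2^2q\,e^{\beta_1^2q}\,d\mu\,d\mu\ \ge\ \iint\big(e^{\beta_1^2q}-e^{(\beta_1^2-\beta_2^2)q}\big)\,d\mu\,d\mu .$$
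If $n=1$, replace $\psi$ by the indicator of a disc, which only decreases the right side. The right side is then the difference between the second moments of $Z_\varepsilon$ at parameters $\kappa-1$ and $\kappa-2$. By (F2) it has a positive limit.

Lemma 5(a) now bounds all negative moments of $Y$. Therefore $1/S'(\zeta)=\|v\|/Y$ is bounded in every $L^p$.

**Step 4: moving derivatives onto the Gaussian.** Let $G$ be a polynomial in $z,\ 1/S',\ S,\ S',\ S'',\dots$, and set
$$\mathcal TG=zG/S'-(G/S')'.$$
This is a polynomial of the same kind. For fixed $\varepsilon$ the numbers $c_B$ are bounded, so all these functions grow at most exponentially in $|z|$. Integrating by parts in $\zeta$ alone gives
$$iy\,E\big[G(\zeta)e^{iyZ_\varepsilon}\big]=E\big[(\mathcal TG)(\zeta)e^{iyZ_\varepsilon}\big].$$

Iterate this $m$ times, starting from $G=S^p$. By Steps 2 and 3,
$$|y|^m\,\big|E[Z_\varepsilon^pe^{iyZ_\varepsilon}]\big|\le C_{m,p}\qquad(m,p=0,1,2,\dots).$$
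Thus the characteristic functions of $Z_\varepsilon$ form a bounded, hence relatively compact, subset of $\mathcal S(\mathbb R)$. They converge pointwise to that of $Z$, so they converge in $\mathcal S(\mathbb R)$. Fourier inversion finishes the proof. ∎

In particular, $P(Z_\varepsilon\le z)\to P(Z\le z)$ for every $z$.

## 4. Theorem 2: the upper bound

In Sections 4 and 5 we first let $\varepsilon\to0$ with $x$ fixed, and then let $x\to\infty$. The symbols $o(\cdot)$ and $\sim$ refer to the second limit. Set
$$\Lambda=2n(\sqrt2-1)\sqrt{\log x},\qquad\lambda=\frac{8x}\Lambda,\qquad\ell(r)=\log\frac xr,\qquad R(r)^2=\frac{\lambda r}{\sqrt{\ell(r)}} .$$
The claimed rate is then
$$I_n\,\frac{x^3}{\log x}=\frac{x^3}{3\Lambda^2}.$$
For $1/x\le r\le t+1$ we have $\ell(r)\asymp\log x$ and $R(r)^2\asymp xr/\log x$. If $r_0=x^{-1+o(1)}$ and $r_1\asymp1$, then
$$\int_{r_0}^{r_1}\frac{dr}{r\sqrt{\ell(r)}}=2\sqrt{\ell(r_0)}-2\sqrt{\ell(r_1)}\sim\frac\Lambda n. \tag{4}$$

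### 4.1 Spreading the paths

Let $r_s=1/x+s$ if $n=1$, and $r_s=1/x+\min(s,t-s)$ if $n=2$. Put
$$R_s=R(r_s),\qquad h_s=\frac1{\log^2x}\int_0^s\frac{du}{r_u}.$$
Uniformly in $s$, we have $|\dot R_s|\sim R_s/2r_s$, $\ 0\le h_s\le C/\log x$ and $|(hR)^{\cdot}_s|\le C|\dot R_s|/\log x$. By (4),
$$\tfrac12\int_0^t\dot R_s^2\,ds\sim\lambda\Lambda/8=x.$$

Let $y_0$ be the centre of a disc on which $\varphi$ is bounded below. If $n=2$, let $z_0$ be such a centre for $\psi$. Under an auxiliary probability $\mathbf P$, take three independent objects:

- a Brownian motion $B$ started from $y_0$ at time $-1/x$, conditioned if $n=2$ to reach $z_0$ at time $t+1/x$;
- a point $a\in\mathbb R^2$ with density $\rho(a)=\frac2\pi(1-|a|^2)_+$;
- a standard Gaussian vector $b\in\mathbb R^2$.

The law of $B$ on $[0,t]$ has density at most $Cx^2$ with respect to $\mathfrak m$. Also
$$\mathbf E|a|^2=\frac13,\qquad\int\rho^2=\frac4{3\pi}.$$
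Define the shift
$$d_s=R_s\,(a+h_sb).$$
The term in $a$ spreads the paths. The term in $b$ has negligible cost, but it makes paths that meet have a large relative velocity.

Let $G$ be the event that all of the following hold:

- $|b|\le\sqrt{\log x}$;
- $|B_0-y_0|\le x^{-1/3}$, and also $|B_t-z_0|\le x^{-1/3}$ if $n=2$;
- $|\int_0^t\dot R\,dB|+|\int_0^t(hR)^{\cdot}\,dB|\le x^{2/3}$.

The two integrals have second moments $O(x)$, so $\mathbf P(G)\to1$. The event $G$ is independent of $a$.

On $G$ we have $d_0=o(1)$, and $d_t=o(1)$ if $n=2$. Hence, on $G$,
$$\varphi(B_0+d_0)\psi(B_t+d_t)\ge c,\qquad\int_0^t\dot d\cdot dB+\frac12\int_0^t|\dot d|^2ds\le(|a|^2+o(1))\,x .$$
For each fixed $(a,b)$, the Cameron–Martin formula gives
$$Z_\varepsilon=\int\varphi(B_0+d_0)\psi(B_t+d_t)\,W(B+d)\,e^{-\int\dot d\cdot dB-\frac12\int|\dot d|^2}\,\mathfrak m(dB).$$

Fix an integer $N\ge2$. For $1\le i\le N$, let $\mathcal A_i=\{(i-1)/N\le|a|^2<i/N\}$ and $\alpha_i=\mathbf P(\mathcal A_i)$. Define
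$$Y_i=\mathbf E[W(B+d)\mid G\cap\mathcal A_i],\qquad Y=\sum_i\alpha_iY_i=\mathbf E[W(B+d)\mid G],\qquad F=\sum_i\alpha_i\log Y_i .$$
Each $Y_i$ is an exponential sum of mean one.

Restrict the Cameron–Martin formula to $G$ and average over $(a,b)$ with $a\in\mathcal A_i$. This gives $\log Z_\varepsilon\ge\log Y_i-(i/N+o(1))x$. Averaging over $i$ yields
$$\log Z_\varepsilon\ge F-\Big(\frac13+\frac1N+o(1)\Big)x, \tag{5}$$
where the $o(1)$ is deterministic and independent of $\varepsilon$.

### 4.2 The variance

**Lemma 6.** We have $\limsup_{\varepsilon\to0}\operatorname{Var}Y\le(1+o(1))\,\sigma^2$, where $\sigma^2=2\Lambda^2/(3x)$.

*Proof.* Take an independent copy $(B',a',b')$. Put $\Theta=B-B'$, $\Delta=d-d'$ and $D=\Theta+\Delta$. Then
$$\operatorname{Var}Y\le\mathbf P(G)^{-2}\,\mathbf E\Big[e^{\beta^2\int_0^tJ_\varepsilon(D_s)ds}-1;\ |b|,|b'|\le\sqrt{\log x}\Big]. \tag{6}$$

*Step 1: the limit $\varepsilon\to0$.* Condition on $a,a',b,b'$. On the event in (6), $\Delta$ is bounded and Lipschitz, with constants depending only on $x$.

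Consider times $u=t_1<\dots<t_m=v$ and points $|z_i|\le2\varepsilon$. The conditional density of $(D_{t_i})_i$ at $(z_i)_i$ is
$$p_{2(u+1/x)}(z_1-\Delta_u)\prod_{i=2}^mp_{2(t_i-t_{i-1})}\big(z_i-z_{i-1}-\Delta_{t_i}+\Delta_{t_{i-1}}\big)\ \Pi(v,z_m-\Delta_v).$$
Here $\Pi=1$ if $n=1$, and $\Pi(v,z)=p_{2(t+1/x-v)}(z)/p_{2(t+2/x)}(0)$ if $n=2$.

Apply $p_{2s}(z-y)=p_{2s}(z)\,e^{z\cdot y/2s-|y|^2/4s}$ to each factor. Each cross term $z\cdot y/2s$ is at most $C_x\varepsilon$. By Cauchy–Schwarz,
$$\sum_{i=2}^m\frac{|\Delta_{t_i}-\Delta_{t_{i-1}}|^2}{t_i-t_{i-1}}\ge\frac{|\Delta_v-\Delta_u|^2}{v-u}.$$
So the density is at most $e^{C_x\varepsilon m}K_\Delta(u,v)\prod_{i\ge2}p_{2(t_i-t_{i-1})}(z_i-z_{i-1})$, where
$$K_\Delta(u,v)=p_{2(u+1/x)}(\Delta_u)\,\exp\Big(-\frac{|\Delta_v-\Delta_u|^2}{4(v-u)}\Big)\,\Pi(v,\Delta_v).$$
With the exponential set to $1$ when $u=v$, this function is continuous and bounded by $C_x$ on $0\le u\le v\le t$.

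Expand the exponential in (6) and compare with (2). Replacing $\beta^2$ by $\beta^2e^{C_x\varepsilon}$ changes $\kappa$ by a quantity that tends to $0$ with $\varepsilon$. Lemma 4 and dominated convergence therefore give
$$\limsup_{\varepsilon\to0}\operatorname{Var}Y\le\mathbf P(G)^{-2}\iint_{0<u<v<t}\mathbf EK_\Delta(u,v)\,U'(v-u)\,du\,dv. \tag{7}$$
Here we dropped the restriction on $b,b'$ after taking the limit.

*Step 2: the kernel.* Write $\tau=v-u$. Then $\mathbf EK_\Delta(u,v)$ equals $4\pi\tau$ times the continuous density of $(D_u,D_v)$ at $(0,0)$. Make the unimodular change of variables to $D_u$ and
$$\widehat D=D_v-\frac{R_v}{R_u}D_u=R_v(h_v-h_u)(b-b')+\Theta_v-\frac{R_v}{R_u}\Theta_u .$$
The vector $\widehat D$ is an isotropic Gaussian and does not involve $a,a'$.

Given $\Theta_u$, each coordinate of $\Theta_v$ has variance at least $2\tau(1-\tau/r_u)_+$. So each coordinate of $\widehat D$ has variance at least $2R_v^2(h_v-h_u)^2+2\tau(1-\tau/r_u)_+$.

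Given everything except $a,a'$, the density of $D_u$ is at most $R_u^{-2}\int\rho^2$. Therefore
$$\mathbf EK_\Delta(u,v)\le\frac4{3\pi R_u^2}\,\omega(u,v),\qquad\omega(u,v)=\frac{\tau}{R_v^2(h_v-h_u)^2+\tau(1-\tau/r_u)_+}. \tag{8}$$

*Step 3: integration.* Let $\tau_*=r_u(\log x)^8/x$. For $\tau\le\tau_*$ we have $\omega\le1+o(1)$. Also $U(\tau_*)\sim4\pi/\ell(r_u)$, uniformly in $u$.

Now let $\tau>\tau_*$. Since $r$ is $1$-Lipschitz, $h_v-h_u\ge\tau/((r_v+\tau)\log^2x)$ and $r_v\le r_u+\tau$. Hence
$$\omega\le\frac{C\log^5x}x\Big(\frac{r_v}\tau+\frac\tau{r_v}\Big)\le\frac C{\log^3x}+\frac{C\log^5x}x\cdot\frac\tau{r_v}.$$
We have $U(t)<\infty$, $\ \tau U'(\tau)\le C$ and $\int_0^tdv/r_v\le C\log x$. So this range contributes $o(1/\log x)$ to $\int\omega\,U'\,dv$.

Altogether, uniformly in $u$,
$$\int_u^t\omega(u,v)\,U'(v-u)\,dv\le(1+o(1))\,\frac{4\pi}{\ell(r_u)}.$$
By (7), (8) and (4),
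$$\limsup_{\varepsilon\to0}\operatorname{Var}Y\le(1+o(1))\,\frac{16}{3\lambda}\int_0^t\frac{du}{r_u\sqrt{\ell(r_u)}}\sim\frac{16\Lambda}{3\lambda}=\sigma^2.\qquad∎$$

### 4.3 Conclusion

Choose $\varepsilon=\varepsilon(x)$ so small that $\operatorname{Var}Y\le(1+o(1))\sigma^2$ and
$$P(Z\le e^{-x})\le P(Z_\varepsilon\le e^{-x})+e^{-x^3}.$$

The $Y_i$ have nonnegative covariances, so $\alpha_i^2\operatorname{Var}Y_i\le\operatorname{Var}Y$. Thus $Y_i-1=O_P(\sigma)$. Since $\sigma\to0$, it follows that $F=Y-1+O_P(\sigma^2)$.

Apply Lemma 5(b) to $F/\sigma$ and $(Y-1)/\sigma$, along any sequence $x\to\infty$. Together with (5), it gives
$$P(Z_\varepsilon\le e^{-x})\le\exp\Big(-(1-o(1))\,\frac{(2/3-1/N)^2x^2}{2\sigma^2}\Big).$$
Finally, $(2x/3)^2/(2\sigma^2)=x^3/(3\Lambda^2)$. Letting $N\to\infty$ proves the upper bound. ∎

## 5. Theorem 2: the lower bound

Fix $\eta\in(0,1/4)$. Constants in this section may depend on $\eta$.

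### 5.1 One short time interval

Let $B$ be a Brownian motion independent of $\xi$, and define
$$A=1\Big\{\max_{s\le\delta}|B_s-B_0|\le\tfrac12\Big\}\int\mathfrak m(dB')\int_0^\delta W_{0,s}(B')\,d_s\,e^{L_{0,s}(B,B')}. \tag{9}$$
By translation invariance, the law of $A$ does not depend on $B_0$.

**Lemma 7.** There are $C,\delta_0>0$ such that, for $\delta\le\delta_0$, $\varepsilon\le\varepsilon_0(\delta)$ and all $q\ge0$,
$$Ee^{-qA}\le\exp\Big(-q\Big(1-\frac\eta2\Big)\frac{4\pi\delta}{\log(1/\delta)}+Cq^2\delta^2\Big).$$

*Proof.* Take $B_0$ uniform on the disc of radius $\sqrt\delta$ about the origin. Let $A_1\le A$ be obtained by restricting (9) to $|B'_0|\le K\sqrt\delta$, where $K>2$. Let $A_2\ge A_1$ be obtained from $A_1$ by removing the indicator.

*First moment.* Let $s\le\delta$ and $|z|\le2\varepsilon\le\sqrt\delta$. Under the restricted measure, the density of $B_s-B'_s$ at $z$ is
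$$P\big(|B_0-z+\sqrt{2s}\,\mathcal N|\le K\sqrt\delta\big),$$
where $\mathcal N$ is a standard planar Gaussian. Fix $K=K(\eta)$ so that this is at least $1-\eta/4$.

We have $EW_{0,s}=1$ and
$$e^{L_{0,\delta}}-1=\int_0^\delta\beta^2J_\varepsilon(B_s-B'_s)\,e^{L_{s,\delta}}\,ds .$$
The Markov property then gives
$$EA_2\ge(1-\eta/4)\int_0^\delta U_\varepsilon(s)\,ds .$$

*Second moment.* Since $EW_{0,s}(B')W_{0,s'}(B'')\le e^{L_{0,\delta}(B',B'')}$,
$$EA_2^2\le\frac1{\pi\delta}\int e^{L_{0,\delta}(B,B')+L_{0,\delta}(B,B'')+L_{0,\delta}(B',B'')}\,d\mathfrak m^{\otimes3},$$
where all three paths start in the disc of radius $K\sqrt\delta$.

By Brownian scaling, the integral is $\delta^3$ times a third moment of the type in (1). That moment has time horizon $1$, test functions $1_{\{|y|\le K\}}$ and $1$, mollification scale $\varepsilon/\sqrt\delta$, and coupling $\beta_\varepsilon\le\beta_{\varepsilon/\sqrt\delta}$. Moments increase with the coupling. So (1) gives $EA_2^2\le C\delta^2$ for $\varepsilon\le\varepsilon_0(\delta)$, with $C$ independent of $\delta$.

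*Conclusion.* By Cauchy–Schwarz, $E(A_2-A_1)\le C\delta e^{-c/\delta}$. Lemma 4 then gives
$$EA_1\ge(1-\eta/2)\,4\pi\delta/\log(1/\delta)$$
for $\delta\le\delta_0$ and $\varepsilon\le\varepsilon_0(\delta)$. The lemma follows from $Ee^{-qA}\le1-qEA_1+q^2EA_1^2/2$. ∎

### 5.2 The control and its cost

Put
$$\gamma=\frac1{x\log^2x},\qquad s_i=\frac{\log^2x}x(1+\gamma)^i,\qquad\delta_i=s_{i+1}-s_i=\gamma s_i .$$
We use the indices $i\ge0$ with $s_{i+1}\le t/3$. The *slabs of index $i$* are $[s_i,s_{i+1}]$ and, if $n=2$, also $[t-s_{i+1},t-s_i]$. Define
$$V_i(y)=(1-\eta)\frac{(R(s_i)^2-|y|^2)_+}{8s_i^2},\qquad V_i^+(y)=\sup_{|y'-y|\le1}V_i(y'),\qquad c_i=\frac{\log(1/\delta_i)}{4\pi}.$$
Uniformly in $i$,
$$c_i\sim\frac{\ell(s_i)}{4\pi},\qquad c_i^2\delta_i\|V_i\|_\infty\le\frac C{\log x},\qquad\int(V_i^+)^2\le(1+o(1))\frac{\pi R(s_i)^6}{192\,s_i^4}. \tag{10}$$
The last bound uses $R(s_i)^2\ge c\log x\to\infty$.

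On a slab of index $i$ with left endpoint $\tau$, define
$$w(s,y)=c_iV_i^+(y)\,\beta\int W_{\tau,s}(B')\,j_\varepsilon(y-B'_s)\,\mathfrak m(dB').$$
Set $w=0$ outside the slabs. Then $w$ is nonnegative and predictable.

Reversing time in the two-path formula for the second moment gives
$$Ew(s,y)^2=c_i^2\,V_i^+(y)^2\,U_\varepsilon(s-\tau).$$
By Lemma 4, $\int_0^{\delta_i}U\sim\delta_i/c_i$. Hence (10) and (4) give
$$\lim_{\varepsilon\to0}\tfrac12E\|w\|_H^2\le(1+o(1))\,\frac{n\lambda^3}{1536}\sum_i\frac{\delta_i}{s_i\sqrt{\ell(s_i)}}\sim\frac{\lambda^3\Lambda}{1536}=\frac{x^3}{3\Lambda^2}. \tag{11}$$

### 5.3 The effect of the control

**Lemma 8.** For $\varepsilon\le\varepsilon_0(x)$, we have $EZ_\varepsilon(\xi-w)\le\exp\big(-(1-\eta)^2x+o(x)\big)$.

*Proof.* *Step 1: reduction to a deterministic potential.* We have
$$Z_\varepsilon(\xi-w)=\int W(B)\,e^{-\beta\langle w,k_B\rangle}\,\mu(dB).$$
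For fixed $B$, weighting by $W(B)$ shifts $\xi$ by $\beta k_B$. This shift multiplies $W_{\tau,s}(B')$ by $e^{L_{\tau,s}(B,B')}$.

Suppose that $\varepsilon\le1/2$ and that $B$ stays within distance $1/2$ of $B_\tau$ during a slab. Then $V_i^+(y)\ge V_i(B_\tau)$ wherever $k_B(s,y)\ne0$ in that slab. Consequently
$$EZ_\varepsilon(\xi-w)\le\int Ee^{-X}\,d\mu,\qquad X=\sum_{\text{slabs}}c_iV_i(B_\tau)A_\tau ,$$
where $A_\tau$ is the variable (9) for the slab starting at $\tau$.

Under Wiener measure and the noise, $A_\tau$ is independent of the path and the noise up to time $\tau$. Apply Lemma 7 with $q=c_iV_i(B_\tau)/\eta$, and use the middle bound in (10). For large $x$ this gives
$$E\big[e^{-c_iV_i(B_\tau)A_\tau/\eta}\,\big|\,\text{path and noise up to }\tau\big]\le e^{-(1-\eta)\delta_iV_i(B_\tau)/\eta}.$$

Put $\Sigma=\sum_{\text{slabs}}\delta_iV_i(B_\tau)$. Bounding $\psi$ by its supremum and conditioning successively, we get
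$$\int Ee^{-(X-(1-\eta)\Sigma)/\eta}\,d\mu\le\|\varphi\|_1\|\psi\|_\infty.$$
Hölder's inequality now gives
$$EZ_\varepsilon(\xi-w)\le C\Big(\int e^{-\Sigma}\,d\mu\Big)^{1-\eta}. \tag{12}$$

*Step 2: a Brownian estimate.* Let $s_i'\in\{s_i,s_{i+1}\}$, and let $B$ start at $0$. We claim that, uniformly for $y$ in a bounded set,
$$E\exp\Big(-\sum_i\delta_iV_i(y+B_{s'_i})\Big)\le e^{-(1-\eta)x/n+o(x)}. \tag{13}$$

Drop the positive part in $V_i$, and use $|y+B|^2\le(1+\eta)|B|^2+(1+1/\eta)|y|^2$. By (4), $\sum_i\delta_iR(s_i)^2/8s_i^2\sim x/n$. Also $\sum_i\delta_i/s_i^2\le2/s_0=o(x)$. It therefore suffices to show that $Ee^Q=e^{o(x)}$, where
$$Q=(1-\eta^2)\sum_i\frac{\delta_i\,|B_{s'_i}|^2}{8s_i^2}.$$

For $g\in L^2(\mathbb R_+;\mathbb R^2)$, Hardy's inequality gives
$$\sum_i\frac{\delta_i}{s_i^2}\Big|\int_0^{s_i'}g\Big|^2\le(1+\gamma)^2\int_0^\infty\Big(\frac1s\int_0^s|g|\Big)^2ds\le4(1+\gamma)^2\|g\|_2^2 .$$
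The first inequality uses $\delta_i/s_i^2=(1+\gamma)^2\int_{s_{i+1}}^{s_{i+2}}s^{-2}ds$.

Thus $Q=\sum_kq_k\zeta_k^2$ with independent standard normals $\zeta_k$ and, for large $x$,
$$0\le2q_k\le(1-\eta^2)(1+\gamma)^2\le1-\eta^2/2 .$$
Since $EQ\le C\log x$, we get $Ee^Q=\prod_k(1-2q_k)^{-1/2}\le e^{C\,EQ}\le x^{C'}$. This proves (13).

*Step 3.* If $n=1$, then (13) gives $\int e^{-\Sigma}d\mu\le e^{-(1-\eta)x+o(x)}$ directly.

If $n=2$, bound the transition density over $[t/3,2t/3]$ by a constant. The integral then factorises. Apply (13) to the first third of the path and to the time reversal of the last third. This gives the same bound.

In both cases, (12) proves the lemma. ∎

### 5.4 Conclusion

Apply (F4) with
$$\Psi=x^3\,1\{Z_\varepsilon>e^{-(1-3\eta)x}\}.$$
By Lemma 8 and Markov's inequality, $E\Psi(\xi-w)\le x^3e^{-\eta x+o(x)}=o(1)$. Using (11) and letting $\varepsilon\to0$, we obtain
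$$P\big(Z\le e^{-(1-3\eta)x}\big)+e^{-x^3}\ge\exp\Big(-(1+o(1))\frac{x^3}{3\Lambda^2}\Big).$$
The term $e^{-x^3}$ is negligible, because $\Lambda\to\infty$. Hence
$$\liminf_{x\to\infty}\frac{\log x}{x^3}\log P(Z\le e^{-x})\ge-\frac{I_n}{(1-3\eta)^3}.$$
Letting $\eta\to0$ completes the proof of Theorem 2. ∎

## 6. Proof of Corollary 3

By Theorem 1, $Z>0$ almost surely, so $\log Z_\varepsilon\Rightarrow\log Z$. Hence $\log Z\overset d=g(\zeta)$ with $g$ convex and nondecreasing. By Theorem 2, $g$ is unbounded below. It is therefore an increasing bijection of $\mathbb R$.

Its inverse $u(y)=\Phi^{-1}(P(\log Z\le y))$ is concave and strictly increasing, and it is smooth by Theorem 1. Thus $u'>0$ everywhere, and
$$e^yf(e^y)=\Phi'(u(y))\,u'(y)>0 .$$

As $y\to-\infty$, Theorem 2 gives $u(y)^2/2\sim I_n|y|^3/\log|y|$. By concavity,
$$u'(0)\le u'(y)\le u(y)-u(y-1)=O(|y|^{3/2}).$$
The asymptotics of $\log f$ follow.

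Finally, $EZ^{-p}=p\int_{\mathbb R}e^{px}P(Z\le e^{-x})\,dx$. By Theorem 2 and Laplace's method,
$$\log EZ^{-p}\sim\sup_{x\ge2}\Big(px-\frac{I_nx^3}{\log x}\Big)\sim\frac23\,p\sqrt{\frac{p\log p}{6I_n}} .$$
Since $(6I_n)^{-1/2}=n(2-\sqrt2)$, this is the stated formula. ∎
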